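\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\ddc}{dd^c}
\newcommand{\osc}{{\rm osc}}
\newcommand{\supp}{{\rm supp}}
\newcommand{\Fix}{{\rm Fix}}
\newcommand{\Cc}{\mathscr{C}}
\newcommand{\Fc}{\mathscr{F}}
\newcommand{\Kc}{\mathscr{K}}
\newcommand{\Vc}{\mathscr{V}}
\newcommand{\Wc}{\mathscr{W}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bt}{{\bf t}}

\title{Horizontal-like maps without a gap\\ in the dynamical degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider an arbitrary invertible horizontal-like map in $\C^k$, with no
condition on its dynamical degrees. We prove that its Green currents are the
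only invariant vertical and horizontal positive closed currents, and that they
attract all such currents at a uniform polynomial rate. We also prove that the
equilibrium measure is hyperbolic. When the entropy is positive, it follows that
this measure is the only one of maximal entropy, is Bernoulli, and is the limit
distribution of the saddle periodic points. Exponential mixing remains open in
this generality.
\end{abstract}

\noindent
{\bf Classification AMS 2020:} Primary 37F80, Secondary 32U40, 32H50, 37D25.

\noindent
{\bf Keywords:} horizontal-like map, Green current, equilibrium measure,
dynamical degree, Lyapounov exponent, periodic point.

\section{Introduction}

Invertible horizontal-like maps, also called H\'enon-like maps, are holomorphic
maps in a convex domain $D=M\times N\subset\C^p\times\C^{k-p}$ which stretch $D$
across $M$ and compress it inside $N$. They are local models for the H\'enon maps
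of \cite{bls}. Dujardin \cite{duj} studied them for $k=2$. In any dimension, Dinh
and Sibony \cite{ds} associated to such a map $f$ an integer $d\geq1$, the
{\it main dynamical degree}, a vertical Green current $T_+$, a horizontal Green
current $T_-$, and a mixing measure $\mu=T_+\wedge T_-$ of maximal entropy $\log d$.

The finer theory involves the other dynamical degrees. For $s\leq p$, the degree
$d_s^+$ is the exponential growth rate, under $f_*$, of the masses of horizontal
positive closed currents of dimension $s$. The degrees $d_s^-$, $s\leq k-p$, are
those of $f^{-1}$, and $d_p^+=d_{k-p}^-=d$. Dinh, Nguy\^en and Sibony
\cite[Thm.~1.1]{dns} assumed that $d$ is strictly larger than all the other
degrees. They proved that $T_\pm$ are the unique invariant currents, that $\mu$ is
hyperbolic, and that $\mu$ is exponentially mixing. Bianchi, Dinh and Rakhimov
\cite{bdr1} showed that the degrees are monotone in $s$, so the hypothesis amounts to
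\begin{equation}\label{gap}
d>\max\big(d^+_{p-1},d^-_{k-p-1}\big).
\end{equation}
The later results also assume (\ref{gap}). This is the case for the regularity and
the woven structure of $T_\pm$ in \cite{bdr2}, and for the equidistribution of
periodic points obtained by Luo and Zhou \cite{lz1}.

Condition (\ref{gap}) can fail, already for $k=3$ and $d=2$, see Section
\ref{s_ex}. The measure $\mu$ may then live on a pluripolar set, and the lower
bounds of \cite{dth,dns} for the positive Lyapounov exponents reduce to $0$.
Here is our main result.

\begin{theorem}\label{th_main}
Let $f$ be any invertible horizontal-like map on $D=M\times N$, with main
dynamical degree $d$.
\begin{enumerate}
\item There is $\beta>0$ such that, for every smooth $(k-p,k-p)$-form $\Psi$ with
compact support in $D$, there is $C>0$ with
$$\big|\langle d^{-n}(f^n)^*R-T_+,\Psi\rangle\big|\leq Cn^{-\beta}$$
for all $n\geq1$ and all vertical positive closed $(p,p)$-currents $R$ of slice
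mass $1$. In particular, every vertical positive closed $(p,p)$-current $R$ with
$f^*R=dR$ is a multiple of $T_+$. The same holds for $f_*$ and $T_-$.
\item Every ergodic invariant probability measure of entropy $\log d$, and in
particular $\mu$, has $p$ strictly positive and $k-p$ strictly negative Lyapounov
exponents.
\end{enumerate}
\end{theorem}

Once hyperbolicity is known, the symbolic method introduced by Luo and Zhou for
compact K\"ahler manifolds \cite{lz2,lz3} applies. It removes (\ref{gap}) from the
main theorem of \cite{lz1}.

\begin{corollary}\label{cor_per}
Let $f$ be any invertible horizontal-like map with $d\geq2$. Then $\mu$ is the
unique measure of maximal entropy, and it is Bernoulli. Let $Q_n$ be a set of fixed
points of $f^n$ containing all the saddle ones with $p$ expanding multipliers.
Then $d^{-n}\sum_{x\in Q_n}\delta_x$ converges to $\mu$.
\end{corollary}

So (\ref{gap}) is superfluous for two of the three conclusions of
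\cite[Thm.~1.1]{dns}. We have not been able to remove it from the third one:
without (\ref{gap}) we obtain the Bernoulli property, but no rate of mixing.

Both parts of Theorem \ref{th_main} come from one estimate. We regard a test form
$\Phi$ with $\ddc\Phi\geq0$ as a function on the normalized vertical currents.
If $f$ is composed with a random affine map at distance at most $r$ from the
identity, one step of the dynamics multiplies the oscillation of this function by
at most $1-c/|\log r|$. Exponentially small perturbations hardly affect smooth
forms, and this gives the first part. For the second part, we use perturbations of
size $e^{-4\epsilon(n-j)}$ at time $j\leq n$. They force the volumes of dimension
less than $p$ to be at most of order $d^nn^{-c/(4\epsilon)}$. An unstable manifold
of dimension less than $p$ which carries the whole entropy would resist these
perturbations and produce a volume of order at least $d^nn^{-k-2}$. This is absurd
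for $\epsilon$ small.

The affine deformations of currents that we use are variants of the structural
discs of \cite{ds}. Harnack's inequality was applied on these discs to
$\ddc$-closed forms in \cite[Prop.~4.2]{dns}. The idea of playing the logarithmic
size of the singularities of plurisubharmonic (p.s.h.) functions against
exponential Lipschitz bounds comes from \cite[Thm.~4.6]{dns}. Comparing volumes
with numbers of separated orbits in Pesin charts is the approach of de Th\'elin
\cite{dth}. That approach loses a factor $e^{o(n)}$, which is too much here. The
theorems of Ledrappier--Young and Atkinson allow us to lose only a power of $n$.

Section \ref{s_osc} contains the estimate on the oscillation. The two parts of
Theorem \ref{th_main} are proved in Sections \ref{s_cv} and \ref{s_mu}, and
Corollary \ref{cor_per} at the end of Section \ref{s_mu}. Examples and questions
are collected in Section \ref{s_ex}.

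\medskip\noindent
{\bf Notation and convention.} The open sets $M$, $N$ are bounded and convex, and
$1\leq p\leq k-1$. We write $x=(z,w)\in M\times N$ and $\omega:=\ddc\|x\|^2$.
A subset of $D$ is {\it vertical} if its projection is relatively compact in $M$,
and {\it horizontal} if its projection is relatively compact in $N$. Currents are
called vertical or horizontal according to their supports. The graph $\Gamma$ of
$f$ is a closed submanifold of $D\times D$, of pure dimension $k$, on which both
projections to $D$ are injective. We fix convex open sets
$$M_0\Subset M_1\Subset M_2\Subset M_3\Subset M,\qquad N_0\Subset N_1\Subset N$$
with $\Gamma\subset(M_0\times N)\times(M\times N_0)$. The set $\Kc$ of points with
a two-sided orbit in $D$ is compact in $M_0\times N_0$. Positivity of horizontal
forms is meant in the strong sense. For vertical currents, any fixed one of the
usual notions can be used. A form is {\it strictly positive} at a point if it is
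interior to the strongly positive cone. The letter $C$ denotes constants which may
change from line to line.

\section{Oscillation of test forms}\label{s_osc}

In this section we recall the operators associated to $f$ and prove the basic
estimate, Proposition \ref{prop_key}.

\medskip\noindent
$\bullet$ {\bf Currents and operators.} The following facts are proved in
\cite{ds} and recalled in \cite[\S2--3]{dns}. None of them requires (\ref{gap}).

The push-forward to $N$ of a vertical positive closed $(p,p)$-current is a
constant, its {\it slice mass}. The mass of the current on a given compact set is
bounded by a constant times its slice mass. The operator $L:=d^{-1}f^*$ preserves
the slice mass. It sends vertical positive closed $(p,p)$-currents on
$M\times N_1$, or on $D$, to currents of the same type on $D$ which are supported
in $\overline M_0\times N$. The current $T_+$ has slice mass $1$ and $LT_+=T_+$.
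After exchanging the factors, $f^{-1}$ is horizontal-like of degree $d$. The map
$f^n$ has degree $d^n$. The map $\Gamma\to N\times M$ given by
$((z,w),(z',w'))\mapsto(w,z')$ is proper of degree $d$.

If $\Phi$ is a smooth horizontal form defined near $\overline M_0\times N$, then
$\Lambda\Phi:=d^{-1}f_*\Phi$ is a smooth form on $D$ supported in
$M\times\overline N_0$. The operator $\Lambda$ commutes with $\ddc$ and preserves
positivity. In bidegree $(k-p,k-p)$ we have
$\langle R,\Lambda\Phi\rangle=\langle LR,\Phi\rangle$.

We work with three convex sets.
\begin{enumerate}
\item[-] $\Vc$ is the set of positive closed $(p,p)$-currents on $M\times N_1$, of
slice mass $1$, supported in $\overline M_3\times N_1$.
\item[-] $\Wc$ is the set of positive closed $(p,p)$-currents on $D$, of slice
mass $1$, supported in $\overline M_1\times N$. By restriction, $\Wc\subset\Vc$.
\item[-] $\Fc$ is the set of smooth real $(k-p,k-p)$-forms $\Phi$ on $D$, supported
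in $M\times\overline N_0$, with $\ddc\Phi\geq0$.
\end{enumerate}
We have $L\Vc\subset\Wc$ and $\Lambda\Fc\subset\Fc$. The {\it oscillation} of
$\Phi\in\Fc$ is the finite number
$$\osc(\Phi):=\sup_{R\in\Vc}\langle R,\Phi\rangle-\inf_{R\in\Vc}\langle R,\Phi\rangle.$$
When $\Phi$ is fixed, we also use the non-negative affine function on $\Vc$
$$g(R):=\sup_{R'\in\Vc}\langle R',\Phi\rangle-\langle R,\Phi\rangle,
\qquad\mbox{and we set}\qquad\delta:=\inf_{R\in\Wc}g(R).$$

Let $(h_t)$ be one of the holomorphic families of affine maps used below, for which
$(h_t)_*R\in\Vc$. Then $t\mapsto\langle R,h_t^*\Phi\rangle$ is smooth and p.s.h.
Indeed, with $H(t,x):=h_t(x)$, this function is the proper push-forward of
$R\wedge H^*\Phi$ to the parameter space, and $R\wedge H^*(\ddc\Phi)$ is positive.
So $t\mapsto g((h_t)_*R)$ is non-negative and plurisuperharmonic. We will apply to
it the weak Harnack inequality: if $E$ is a compact subset of a domain $G$, then
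\begin{equation}\label{harnack}
\int_Ev\leq C_{E,G}\inf_Ev\qquad\mbox{for every superharmonic } v\geq0 \mbox{ on } G.
\end{equation}

\medskip\noindent
$\bullet$ {\bf A strictly positive vertical form.} For $\theta\in\C$, $b\in\C^p$ and
a $p\times(k-p)$ matrix $B$, put
$$h_{\theta,B,b}(z,w):=(\theta z+Bw+b,w).$$
Let $\widetilde G$ be the set of $(\theta,B,b)$ such that $\theta z+Bw+b\in M_3$
for all $(z,w)\in\overline M_2\times\overline N_1$. It is open and convex. It
contains $(1,0,0)$ and the points $(0,0,b)$ with $b\in M_3$. Fix a smooth
probability density $\varrho(B,b)$ with compact support, such that
$\{0\}\times\supp(\varrho)\subset\widetilde G$ and $\varrho(0,b)>0$ for
$b\in\overline M_1$. Define
$$S_0:=\int[z=Bw+b]\,\varrho(B,b)\,dB\,db\ \in\Vc.$$
This current is smooth. Its value at $(z,w)$ is $\int\varrho(B,z-Bw)\,\alpha_B\,dB$,
where $\alpha_B$ is the pull-back of the Lebesgue form of $\C^p$ by
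$(z,w)\mapsto z-Bw$. A linear functional which vanishes on $\alpha_B$ for $B$ in an
open set vanishes, by analyticity, on all decomposable positive $(p,p)$-forms. So
it is zero. It follows that $S_0$ is strictly positive on
$\overline M_1\times\overline N_1$.

\begin{lemma}\label{lem_mass}
Let $M'\Subset M_1$ be open. There is $C>0$ such that
$$\int_{M'\times N}\ddc\Phi\wedge\omega^{p-1}\leq C\,\osc(\Phi)\qquad
\mbox{for all }\Phi\in\Fc.$$
\end{lemma}
\begin{proof}
Let $\chi(z)\geq0$ be smooth, with compact support in $M_1$ and equal to $1$ on $M'$.
The form $Y:=\ddc(\chi\omega^{p-1})$ is closed and vertical, and its push-forward to
$N$ is zero. So $S_0\pm aY\in\Vc$ for a small $a>0$. By Stokes' formula,
$$2a\int\chi\,\ddc\Phi\wedge\omega^{p-1}=\langle S_0+aY,\Phi\rangle-
\langle S_0-aY,\Phi\rangle\leq\osc(\Phi).\qedhere$$
\end{proof}

The next lemma says that if some current in $\Wc$ almost maximizes
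$\langle\cdot,\Phi\rangle$, then so does a vertical plane.

\begin{lemma}\label{lem_plane}
There is $C>0$ such that for every $\Phi\in\Fc$ there is $b_0\in M_1$ with
$g([z=b_0])\leq C\delta$.
\end{lemma}
\begin{proof}
Fix a smooth probability density $\phi$ with compact support in $M_1$, and let
$R_*:=\int[z=b]\,\phi(b)\,db$. It is enough to show that $g(R_*)\leq Cg(R)$ for all
$R\in\Wc$, with $C$ independent of $R$ and $\Phi$.

Let $R'$ be the convolution of $R$ with a fixed smooth radial probability density of
small support in $\C^k$, restricted to $M\times N_1$. It is supported in
$\overline M_2\times N_1$, and its coefficients are bounded independently of $R$. By
superharmonicity with respect to translations, $g(R')\leq g(R)$. Choose $\theta_0>0$
such that $E:=\{|\theta|\leq\theta_0\}\times\supp(\varrho)$ is contained in
$\widetilde G$. For $|\theta|\leq\theta_0$, define
$$S_\theta:=\int(h_{\theta,B,b})_*R'\,\varrho(B,b)\,dB\,db\ \in\Vc.$$
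Since $(h_{0,B,b})_*R'=[z=Bw+b]$, this agrees with the previous definition for
$\theta=0$.

We claim, as in \cite[Lemma 2.5]{ds}, that $S_\theta-S_0$ has coefficients bounded by
$C|\theta|$. Let $\Psi$ be a test form on $M\times N_1$. We have
$\langle S_\theta,\Psi\rangle=\langle R',\Psi_\theta\rangle$, where $\Psi_\theta$ is
the $\varrho$-average of $h_{\theta,B,b}^*\Psi$. We replace the variable $b$ by
$z'=\theta z+Bw+b$. The coefficients of $\Psi_\theta$ at $(z,w)$ become sums of
integrals
$$\int P(\theta,B)\,\varrho(B,z'-\theta z-Bw)\,\Psi_{IJ}(z',w)\,dz'\,dB,$$
where the $\Psi_{IJ}$ are the coefficients of $\Psi$ and the $P$ are polynomials in
$\theta,B$ and their conjugates. Hence
$|\Psi_\theta-\Psi_0|(z,w)\leq C|\theta|\int|\Psi(z',w)|\,dz'$. As $R'$ is bounded, we
get $|\langle S_\theta-S_0,\Psi\rangle|\leq C|\theta|\,\|\Psi\|_{L^1}$. This is the
claim.

Now $S_0$ is strictly positive on $\overline M_1\times\overline N_1$, and $R_*$ is
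supported in $M_1\times N$. So, after reducing $\theta_0$, there is $0<a<1$ such that
$S_\theta-aR_*\geq0$ for $|\theta|\leq\theta_0$. Both $\theta_0$ and $a$ are
independent of $R$. Thus $(1-a)^{-1}(S_\theta-aR_*)\in\Vc$, and therefore
$g(S_\theta)\geq a\,g(R_*)$. Finally, apply (\ref{harnack}) to the function
$g((h_{\theta,B,b})_*R')$ on $\widetilde G$ and to the compact set
$E\cup\{(1,0,0)\}$. We obtain
$$a\pi\theta_0^2\,g(R_*)\leq\int_{|\theta|\leq\theta_0}g(S_\theta)\leq Cg(R')\leq Cg(R).\qedhere$$
\end{proof}

\noindent
$\bullet$ {\bf Random perturbations.} For $t=(\tau,b)\in\C\times\C^p$, put
$$h_t(z,w):=\big((1+\tau)z+b,\,w\big).$$
Fix $0<r_*<1/2$ such that $h_t(\overline M_0)\subset M_1$ for $\|t\|\leq r_*$. Here we
use the same letter for the action of $h_t$ on the variable $z$. For such $t$, define
$\Lambda_t\Phi:=\Lambda(h_t^*\Phi)$. This is $d^{-1}$ times the push-forward of $\Phi$
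by $f\circ h_t^{-1}$. For $0<r\leq r_*$, let $\Lambda^{(r)}$ be the average of
$\Lambda_t$ over the ball $\|t\|\leq r$. These operators preserve $\Fc$.

\begin{proposition}\label{prop_key}
There is a constant $0<c<\log2$ such that
$$\osc\big(\Lambda^{(r)}\Phi\big)\leq\Big(1-\frac{c}{|\log r|}\Big)\osc(\Phi)
\qquad\mbox{for all }\Phi\in\Fc\mbox{ and }0<r\leq r_*.$$
\end{proposition}
\begin{proof}
The set $G:=\{t:\ h_t(\overline M_0)\subset M_3\}$ is open and convex. It contains the
ball $\|t\|\leq r_*$ and the set $\{-1\}\times\overline M_1$. Fix $R\in\Vc$. The function
$v(t):=g\big((h_t)_*LR\big)$ is non-negative and plurisuperharmonic on $G$. Let $A(r)$
be its average over the ball $\|t\|\leq r$. Then
$$\langle R,\Lambda^{(r)}\Phi\rangle=\sup_{R'\in\Vc}\langle R',\Phi\rangle-A(r).$$
For $\|t\|\leq r_*$ we have $(h_t)_*LR\in\Wc$. Hence
$\delta\leq A(r)\leq\osc(\Phi)$.

With $b_0$ as in Lemma \ref{lem_plane}, we have $v(-1,b_0)=g([z=b_0])\leq C\delta$.
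By (\ref{harnack}), $A(r)\leq C\delta$ for $r_*/2\leq r\leq r_*$. Since $-v$ is p.s.h.,
$A$ is a concave function of $\log r$. As $A(r_*)\geq0$, this gives
$$A(r)\leq A(r_*/2)\,\frac{\log(r_*/r)}{\log2}\qquad\mbox{for } r\leq r_*/2.$$
So $A(r)\leq C|\log r|\,\delta$ for all $r\leq r_*$, with $C$ independent of $R$ and
$\Phi$. Letting $R$ vary, we get
$$\osc(\Lambda^{(r)}\Phi)\leq\min\big(\osc(\Phi)-\delta,\ C|\log r|\,\delta\big)
\leq\frac{C|\log r|}{1+C|\log r|}\,\osc(\Phi).$$
The proposition follows because $|\log r|\geq\log2$.
\end{proof}

\section{Convergence theorems}\label{s_cv}

We apply Proposition \ref{prop_key} first with perturbations that are too small to be
seen by smooth forms, and then with arbitrary ones.

\medskip\noindent
$\bullet$ {\bf Convergence towards the Green currents.} Let $\|\cdot\|_1$ denote the
$\Cc^1$ norm on $\overline M_3\times N$.

\begin{proposition}\label{prop_poly}
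There are $\beta>0$ and $C>0$ such that
$\osc(\Lambda^n\Phi)\leq C(n+1)^{-\beta}\|\Phi\|_1$ for all $\Phi\in\Fc$ and $n\geq0$.
\end{proposition}
\begin{proof}
The values of $\Lambda\Phi$ on $\overline M_3\times N$ only involve the compact part of
$\Gamma$ lying in
$(\overline M_0\times\overline N_0)\times(\overline M_3\times\overline N_0)$. So there is
$A\geq1$ with $\|\Lambda\Phi\|_1\leq A\|\Phi\|_1$ on $\Fc$. Assume that $\|\Phi\|_1=1$,
and put $\Phi_n:=\Lambda^n\Phi$ and $o_n:=\osc(\Phi_n)$. For $R\in\Vc$ and
$\|t\|\leq r\leq r_*$,
$$|\langle R,\Lambda_t\Phi_n-\Phi_{n+1}\rangle|=
|\langle LR,h_t^*\Phi_n-\Phi_n\rangle|\leq CrA^n.$$
Take $r=r_*(2A)^{-n}$. By Proposition \ref{prop_key}, there is $0<\beta<1$, independent
of $n$ and $\Phi$, such that
$$o_{n+1}\leq\Big(1-\frac{\beta}{n+1}\Big)o_n+C2^{-n}.$$
Since $\big(\frac{n+2}{n+1}\big)^\beta\leq1+\frac{\beta}{n+1}$, we deduce that
$$(n+2)^\beta o_{n+1}\leq(n+1)^\beta o_n+C(n+2)2^{-n}.$$
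As $o_0\leq C$, the sequence $(n+1)^\beta o_n$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_main}, part 1]
We can assume that $\Psi$ is real. By averaging planes close to horizontal ones, we
obtain a smooth horizontal positive closed $(k-p,k-p)$-form $Z$ on $D$ which is
strictly positive on $\supp(\Psi)$, cf.\ \cite[Lemma 2.2]{ds}. For $a$ large, the
horizontal forms $\Psi^-:=a\|x\|^2Z$ and $\Psi^+:=\Psi+\Psi^-$ satisfy
$\ddc\Psi^\pm\geq0$. So $\Lambda\Psi^\pm\in\Fc$. The currents $LR$ and $T_+=LT_+$ belong
to $\Vc$. Hence, for $n\geq2$,
$$|\langle L^nR-T_+,\Psi^\pm\rangle|=|\langle LR-T_+,\Lambda^{n-1}\Psi^\pm\rangle|
\leq\osc(\Lambda^{n-1}\Psi^\pm)\leq Cn^{-\beta}.$$
The case $n=1$ is clear. The uniqueness follows, because a vertical positive closed
current of slice mass $0$ vanishes. For $T_-$, replace $f$ by $f^{-1}$.
\end{proof}

\noindent
$\bullet$ {\bf Volumes of small dimension along perturbed orbits.} For a sequence
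$\bt=(t_0,\ldots,t_{n-1})$ with $\|t_j\|\leq r_*$, put
$$F_\bt:=(f\circ h_{t_{n-1}}^{-1})\circ\cdots\circ(f\circ h_{t_0}^{-1})
\qquad\mbox{and}\qquad\Lambda_\bt:=\Lambda_{t_{n-1}}\circ\cdots\circ\Lambda_{t_0}.$$
So $\Lambda_\bt=d^{-n}(F_\bt)_*$ on smooth horizontal forms. Let $c$ be the constant of
Proposition \ref{prop_key}.

\begin{proposition}\label{prop_vol}
Let $\psi$ and $\psi_0$ be smooth p.s.h.\ functions on $D$, with absolute values at most
$Q$. Assume that $\psi_0$ depends only on $w$ and that $\psi=\psi_0$ outside
$M\times\overline N_0$. Let $0\leq u\leq p-1$ and $r_0,\ldots,r_{n-1}\in(0,r_*]$. Then
there is a sequence $\bt$ with $\|t_j\|\leq r_j$ such that
$$\int_{M_0\times N}\Lambda_\bt\big((\ddc\psi)^{k-u}\big)\wedge\omega^u\leq
C_Q\prod_{j=0}^{n-1}\Big(1-\frac{c}{|\log r_j|}\Big),$$
where $C_Q$ depends only on $Q$, $f$ and the fixed domains.
\end{proposition}
\begin{proof}
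As $\psi_0$ depends on $k-p$ variables, $(\ddc\psi_0)^{k-p+1}=0$. So
$(\ddc\psi)^{k-s}$ is horizontal for $s\leq p-1$. The form
$$\Phi:=(\psi-\psi_0)\sum_{i=0}^{k-p}(\ddc\psi)^i\wedge(\ddc\psi_0)^{k-p-i}$$
satisfies $\ddc\Phi=(\ddc\psi)^{k-p+1}$, and thus belongs to $\Fc$. The currents in $\Vc$
have bounded mass near $\overline M_3\times\overline N_0$. By the
Chern--Levine--Nirenberg inequality \cite[III.3]{dem}, $\osc(\Phi)$ is bounded in terms
of $Q$.

Fix an open set $M'$ with $M_0\Subset M'\Subset M_1$. The form
$\Lambda^{(r_{n-1})}\cdots\Lambda^{(r_0)}\Phi$ is the average of the forms
$\Lambda_\bt\Phi$. By Proposition \ref{prop_key} and Lemma \ref{lem_mass}, the mass of
its $\ddc$ on $M'\times N$ is at most $C_Q\prod(1-c/|\log r_j|)$. So the same bound holds
for some $\bt$. We fix this $\bt$ and put
$\Theta_s:=\Lambda_\bt\big((\ddc\psi)^{k-s}\big)$ for $s\leq p-1$. We have just bounded
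the mass of $\Theta_{p-1}$ on $M'\times N$.

For $s\leq p-2$, we have
$\Theta_s=\ddc\big((\psi\circ F_\bt^{-1})\,\Theta_{s+1}\big)$. All these forms are
horizontal. So, for a cut-off function $\chi(z)\geq0$ with compact support in $M'$,
Stokes' formula gives
$$\int\chi\,\Theta_s\wedge\omega^s=\int(\psi\circ F_\bt^{-1})\,\Theta_{s+1}\wedge
\ddc\chi\wedge\omega^s\leq C_\chi Q\int_{\supp(\chi)\times N}\Theta_{s+1}\wedge\omega^{s+1}.$$
We conclude by applying this $p-1-u$ times, with nested cut-off functions equal to $1$
on $M_0$.
\end{proof}

\section{Properties of the equilibrium measure}\label{s_mu}

We now prove the second part of Theorem \ref{th_main} and Corollary \ref{cor_per}.
Throughout this section, $\nu$ is an ergodic invariant probability measure of entropy
$\log d$. It is supported on $\Kc$. Exponents are counted with their complex
multiplicities.

\medskip\noindent
$\bullet$ {\bf Tools from ergodic theory.} The results we need are stated for
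diffeomorphisms of compact manifolds. The following standard device reduces our
situation to that one. Let $\T$ be the quotient of $\C^k$ by a lattice having a
fundamental domain which contains $D$. Let $\phi_\pm:\T\to\T$ be smooth maps equal to
$f^{\pm1}$ near $\Kc$. Let $\phi_0$ be a diffeomorphism of $\T$ equal to $y\mapsto ay$
near $0$, with $a>0$ small. Then
$$\widetilde f(x,y):=(x',\phi_-(x')-x),\qquad\mbox{where } x':=\phi_+(x)+\phi_0(y),$$
is a smooth diffeomorphism of $\T^2$. Near $\Kc\times\{0\}$, it satisfies
$\widetilde f(x,0)=(f(x),0)$ and it contracts $\|y\|$ by a factor at least $2$. Hence the
additional exponents are negative, and the local unstable manifolds are those of $f$.
Moreover, any two-sided orbit which stays close enough to $\Kc\times\{0\}$ lies in this
set. We identify $\Kc$ with $\Kc\times\{0\}$. We denote by $W^u(x)$ the unstable manifold
of $x$ for $\widetilde f$, and by $E^u(x)$ its tangent space at $x$.

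Let $u$ be the number of strictly positive exponents of $\nu$. The case $u=0$ is allowed;
the manifolds and graphs of dimension $u$ below are then points, of volume $1$. We use
three classical results.

\smallskip\noindent
{\it Lyapounov charts} \cite[Thm.~S.2.10]{kh}. Let $\epsilon>0$ be such that the positive
exponents are larger than $5\epsilon$. We endow $\C^u\times\C^{k-u}$ with the norm
$\max(\|v'\|,\|v''\|)$. On an invariant set of full measure, there are a measurable
function $\ell\geq1$ with $\ell\circ f^{\pm1}\leq e^\epsilon\ell$, and $\C$-linear
isomorphisms $C_x:\C^u\times\C^{k-u}\to\C^k$ sending $\C^u$ to $E^u(x)$, such that
$\|C_x\|\leq1$, $\|C_x^{-1}\|\leq\ell(x)$ and
$$C_{f(x)}^{-1}\circ Df(x)\circ C_x=(A_x,B_x)\quad\mbox{with}\quad
\|A_x^{-1}\|\leq e^{-4\epsilon},\quad\|B_x\|\leq e^\epsilon.$$

\noindent
{\it The Ledrappier--Young theorem} \cite[\S3.1 and Cor.~5.3]{ly}. There is a measurable
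partition $\xi$ such that $f^{-1}\xi$ refines $\xi$, such that $\xi(x)$ is a neighbourhood
of $x$ in $W^u(x)$ for almost every $x$, and such that $H_\nu(f^{-1}\xi\,|\,\xi)$ equals
the entropy of $\nu$. Zero exponents are allowed here. Let $\nu_x$ be the conditional
measure on $\xi(x)$ and put
$$I_n(x):=-\log\nu_x\big((f^{-n}\xi)(x)\big).$$
Then $I_n=\sum_{j=0}^{n-1}I_1\circ f^j$ and $\int I_1\,d\nu=\log d$.

\smallskip\noindent
{\it Atkinson's theorem} \cite{atk}. Let $\varphi\in L^1(\nu)$ have mean zero and let
$\nu(P)>0$. Then for almost every $x\in P$ there are infinitely many $n$ with
$f^n(x)\in P$ and $\big|\sum_{j=0}^{n-1}\varphi(f^j(x))\big|<1$.

\medskip
We also need the graph transform for perturbed orbits. Let $x$ have a Lyapounov chart and
write $x_j:=f^j(x)$. For $\sigma>0$, consider the box
$$Q(x,\sigma):=x+C_x\{\|v'\|<\sigma,\ \|v''\|<\sigma\}.$$
It lies in the Euclidean ball $B(x,\sigma)$. An {\it admissible graph} in this box is the
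set corresponding to $\{v''=\gamma(v')\}$, where $\gamma$ is a $1$-Lipschitz holomorphic
map from $\{\|v'\|<\sigma\}$ to $\{\|v''\|<\sigma\}$.

\begin{lemma}\label{lem_graph}
There is $\eta>0$, depending only on $f$ and $\epsilon$, with the following property.
Assume that
$$e^{2\epsilon}\leq\sigma'/\sigma\leq e^{3\epsilon},\qquad\ell(x_1)\sigma\leq\eta,\qquad
\ell(x_1)\|t\|\leq\eta\sigma.$$
Then the image by $f\circ h_t^{-1}$ of an admissible graph in $Q(x,\sigma)$ intersects
$Q(x_1,\sigma')$ in an admissible graph.
\end{lemma}
\begin{proof}
The map $f$ has bounded $\Cc^2$ norm near $\Kc$. So, for $\eta$ small, $f\circ h_t^{-1}$
reads in the charts as $(A_xv',B_xv'')+e(v)$, with $\|e\|\leq C\eta\sigma$ and
$\|De\|\leq C\eta$ on the box. Write $e=(e',e'')$. If $\|y\|<\sigma'$, the map
$$v'\mapsto A_x^{-1}\big(y-e'(v',\gamma(v'))\big)$$
is a contraction. It takes values in the ball of radius
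$e^{-4\epsilon}(e^{3\epsilon}+C\eta)\sigma<\sigma$, so it has a unique fixed point. Hence
the image has exactly one point above each such $y$, and this point depends holomorphically
on $y$. Its second coordinate has norm at most $(e^\epsilon+C\eta)\sigma<\sigma'$. The
Lipschitz constant of the new graph is at most
$(e^\epsilon+C\eta)/(e^{4\epsilon}-C\eta)\leq1$.
\end{proof}

\noindent
$\bullet$ {\bf Lyapounov exponents.}

\begin{proof}[Proof of Theorem \ref{th_main}, part 2]
It is enough to show that $u\geq p$. Indeed, the same result for $f^{-1}$ then gives $k-p$
negative exponents. Assume that $u\leq p-1$. Choose $\epsilon$ as above and so small that
\begin{equation}\label{eps}
\frac{c}{4\epsilon}>k+2,
\end{equation}
where $c$ is the constant of Proposition \ref{prop_key}. In what follows, the constants may
depend on $\epsilon$ but not on $n$.

\medskip\noindent
{\bf Step 1: choice of a local unstable manifold.} Let $P$ be the set of $x$ such that
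$\ell(x)\leq\ell_0$ and such that $\xi(x)$ contains the ball of center $x$ and radius
$\kappa$ for the intrinsic metric of $W^u(x)$. We fix $\ell_0$ large and $\kappa$ small so
that $\nu(P)>0$. By Atkinson's theorem for $I_1-\log d$, almost every point of $P$ belongs
to infinitely many of the sets
$$E_n:=\big\{x\in P\cap f^{-n}(P):\ I_n(x)\geq n\log d-1\big\}.$$
Choose an atom of $\xi$ whose conditional measure $m$ satisfies $m(P)>0$, and such that all
the almost sure properties above hold $m$-almost everywhere. From now on we only consider
points of this atom which have these properties.

The unstable manifold containing the atom is second countable. So we can find a point
$x_*=(z_*,w_*)$ and $s>0$ with the following properties. The ball $B(x_*,2s)$ is relatively
compact in $M_0\times N_0$. The local unstable manifold $W$ of $x_*$ in $B(x_*,s)$ is the
zero set of a holomorphic submersion
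$$H:B(x_*,s)\to\C^{k-u},\qquad\|H\|\leq1/2,$$
of the form $v''-\gamma_*(v')$ in the chart at $x_*$. Finally, $W':=W\cap B(x_*,s/8)$
satisfies $m(P\cap W')>0$. Near $W'$, the level set $\{H=b\}$ is the translate of $W$ by a
vector of norm at most $\|b\|$. By the Borel--Cantelli lemma,
$\sum_nm(E_n\cap W')=\infty$. Therefore
\begin{equation}\label{bc}
m(E_n\cap W')\geq n^{-2}
\end{equation}
for infinitely many $n$. We consider only such $n$, and take them large.

For $x\in E_n\cap W'$, we have $\ell(x_j)\leq\ell_0e^{\epsilon(n-j)}$ for $0\leq j\leq n$.
Moreover, $W$ is tangent to $E^u(x)$ at $x$, it has bounded curvature near $W'$, and
$\|C_x^{-1}\|\leq\ell_0$. Hence, for $\sigma$ small, uniformly in $x$,
\begin{equation}\label{adm}
\{H=b\}\cap Q(x,\sigma)\mbox{ is an admissible graph when }\|b\|<\sigma/(4\ell_0).
\end{equation}

\medskip\noindent
{\bf Step 2: many separated orbits.} Fix $\rho>0$ smaller than the distance from $\Kc$ to
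the boundary of $M_0\times N_0$, and such that $3\rho\ell_0^2\leq\eta$, $3\rho\ell_0<\kappa$
and $\rho^2\leq r_*$. Put
$$\rho_j:=\rho\,e^{-3\epsilon(n-j)}\qquad\mbox{for }0\leq j\leq n.$$
We say that $x,y\in E_n\cap W'$ are {\it close} if $\|x_j-y_j\|\leq2\rho_j$ for all
$0\leq j\leq n$.

We claim that in this case $y\in(f^{-n}\xi)(x)$. Put
$\sigma_j:=3\rho\ell_0e^{-2\epsilon(n-j)}$. Then $2\rho_j\ell(x_j)<\sigma_j$, so
$y_j\in Q(x_j,\sigma_j)$. We also have $\ell(x_{j+1})\sigma_j\leq\eta$ for $j<n$. Apply
Lemma \ref{lem_graph} $n$ times with $t=0$, starting from $W\cap Q(x,\sigma_0)$, which is
admissible by (\ref{adm}). We find that $x_n$ and $y_n$ lie on the same admissible graph in
$Q(x_n,\sigma_n)$, and that this graph is contained in $W^u(x_n)$. So their intrinsic
distance is at most $\sigma_n<\kappa$. As $x_n\in P$, we get $y_n\in\xi(x_n)$, which proves
the claim.

Consequently, the set of points close to a given $x$ has $m$-measure at most
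$e^{-I_n(x)}\leq e\,d^{-n}$. Let $X$ be a maximal subset of $E_n\cap W'$ in which no two
distinct points are close. By (\ref{bc}),
\begin{equation}\label{count}
\#X\geq e^{-1}n^{-2}d^n.
\end{equation}

\medskip\noindent
{\bf Step 3: these orbits resist perturbations.} Put
$$r_j:=\rho^2e^{-4\epsilon(n-j)}\quad\mbox{for }0\leq j<n,\qquad\mbox{and}\qquad
r:=\rho_0/(4\ell_0).$$
Let $\bt$ be any sequence with $\|t_j\|\leq r_j$. For $x\in X$ we have
$\ell(x_{j+1})\rho_j\leq\eta$ and $\ell(x_{j+1})r_j\leq\eta\rho_j$. So Lemma \ref{lem_graph}
applies to the boxes $Q(x_j,\rho_j)$ and the maps $f\circ h_{t_j}^{-1}$.

Let $\|b\|<r$. By (\ref{adm}), we obtain an open subset $U(x,b)$ of $\{H=b\}$ with two
properties. First, the perturbed orbit of each of its points is in $Q(x_j,\rho_j)$ at time
$j$, for $0\leq j\leq n$. Second, $F_\bt(U(x,b))$ is an admissible graph in $Q(x_n,\rho)$.
This graph lies in $M_0\times N$. Since $\|C_{x_n}^{-1}\|\leq\ell_0$, its volume is bounded
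from below by a positive constant independent of $n$. For a fixed $b$, the sets $U(x,b)$,
$x\in X$, are disjoint, because a common point would make two points of $X$ close. They are
contained in $B(x_*,s/4)$ for $n$ large. By (\ref{count}), there is $c_1>0$ such that
\begin{equation}\label{low}
\sum_{x\in X}\int_{F_\bt(U(x,b))}\omega^u\geq c_1n^{-2}d^n\qquad\mbox{for }\|b\|<r.
\end{equation}

\medskip\noindent
{\bf Step 4: the contradiction.} The function
$$\varphi:=3+\frac{\log(\|H\|^2+r^2)}{|\log r|}$$
is smooth and p.s.h.\ on $B(x_*,s)$, with values in $[1,3]$. Let $\widetilde\max$ be a
regularized maximum which coincides with $\max$ when its arguments differ by at least $1/2$
\cite[I.5.18]{dem}. Put
$$\psi_1:=\widetilde\max\big(\varphi,\,5s^{-2}\|x-x_*\|^2\big)\quad\mbox{on }B(x_*,s),$$
and extend it by $5s^{-2}\|x-x_*\|^2$ outside this ball. It is smooth and p.s.h., equal to
$\varphi$ on $B(x_*,s/4)$, and bounded on $D$ independently of $n$. Choose a smooth convex
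function $\psi_0(w)$, independent of $n$, which vanishes for $\|w-w_*\|\leq s$ and exceeds
$1+\sup_D\psi_1$ for $\|w-w_*\|\geq2s$. Then $\psi:=\widetilde\max(\psi_1,\psi_0)$ and
$\psi_0$ satisfy the hypotheses of Proposition \ref{prop_vol}, with $Q$ independent of $n$.
Let $\bt$ be given by that proposition, and put
$$J:=\int_{M_0\times N}\Lambda_\bt\big((\ddc\psi)^{k-u}\big)\wedge\omega^u.$$
We have
$$J\leq C\prod_{i=1}^n\Big(1-\frac{c}{2|\log\rho|+4\epsilon i}\Big)\leq Cn^{-c/(4\epsilon)}.$$

On the other hand, $\psi=\varphi$ on $B(x_*,s/4)$. So, on this ball,
$$(\ddc\psi)^{k-u}=|\log r|^{u-k}\int[H=b]\,d\lambda_r(b),$$
where $\lambda_r$ is the measure $\big(\ddc\log(\|b\|^2+r^2)\big)^{k-u}$ on $\C^{k-u}$. By
scaling, $\lambda_r\{\|b\|<r\}$ is a positive constant. Since $|\log r|\leq Cn$, inequality
(\ref{low}) gives $J\geq c_2n^{-k-2}$ with $c_2>0$. For $n$ large, these two bounds
contradict (\ref{eps}).
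\end{proof}

\noindent
$\bullet$ {\bf Periodic points.} The following count is mentioned in \cite[\S6]{dns}. We
include the short proof.

\begin{lemma}\label{lem_count}
The map $f^n$ has $d^n$ fixed points, counted with multiplicity.
\end{lemma}
\begin{proof}
Fix $(z_0,w_0)\in M_0\times N_0$. For $0\leq a\leq1$, consider the points
$((z,w),(z',w'))$ of the graph of $f^n$ such that
$$z'=az+(1-a)z_0\qquad\mbox{and}\qquad w=aw'+(1-a)w_0.$$
By convexity, they belong to $(M_0\times N_0)^2$, hence to a fixed compact subset of the
graph. They form a compact analytic set, which is therefore finite. Their number, counted
with multiplicity, does not depend on $a$. It is $d^n$ for $a=0$, and for $a=1$ we get the
fixed points.
\end{proof}

We will use the coding theorem of Ben Ovadia \cite{bo}, made injective by Buzzi
\cite[Main Theorem and \S1.2]{buz}. For an ergodic hyperbolic measure $\nu$ of
$\widetilde f$, it provides a Markov shift $(\Sigma,\sigma)$ on a countable alphabet and an
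injective H\"older map $\pi:\Sigma\to\T^2$, with $\pi\circ\sigma=\widetilde f\circ\pi$ and
$\nu(\pi(\Sigma))=1$. Moreover, the tangent space at $\pi(\alpha)$ has a splitting
$E^s\oplus E^u$ which depends continuously on $\alpha\in\Sigma$. The first summand is
exponentially contracted in the future, and the second one in the past.

\begin{proof}[Proof of Corollary \ref{cor_per}]
We follow the scheme of \cite{lz2,lz3}; the only addition is a localization on $\Kc$. By
Theorem \ref{th_main}, $\nu$ is hyperbolic. Let $\widehat\nu$ be its lift to $\Sigma$. Let
$\Sigma'$ be the set of sequences in which every word of length $2l+1$ has positive
$\widehat\nu$-measure. Taking these words as a new alphabet makes $\Sigma'$ a Markov shift.
It carries $\widehat\nu$, and it is irreducible because $\widehat\nu$ is ergodic. For $l$
large, H\"older continuity shows that the invariant set $\pi(\Sigma')$ is as close to $\Kc$
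as we wish. So it is contained in $\Kc$. By Lemma \ref{lem_count}, the set $\Fix_n$ of fixed
points of $\sigma^n$ in $\Sigma'$ has at most $d^n$ elements.

By Gurevich's theorems \cite{gur}, the entropy of $\Sigma'$ is then at most $\log d$. Hence
$\widehat\nu$ is its measure of maximal entropy, $\Sigma'$ is positive recurrent, and
$\widehat\nu$ is a Markov measure with full support. Let $q$ be the period of $\Sigma'$. The
renewal theorem \cite[Ch.~7]{kit} gives, for every cylinder $Z$,
$$d^{-n}\#(\Fix_n\cap Z)\longrightarrow q\,\widehat\nu(Z)\qquad
\mbox{as }n\to\infty\mbox{ along multiples of }q.$$
Summing over the cylinders of length one, we get $q=1$. So $\widehat\nu$, and hence $\nu$, is
Bernoulli \cite[Thm.~3.1]{sar}. Moreover, the measures
$d^{-n}\sum_{\alpha\in\Fix_n}\delta_\alpha$ have mass at most $1$, so they converge weakly to
$\widehat\nu$.

By continuity and since $\widehat\nu$ has full support, $E^u$ has real dimension $2p$ on all
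of $\Sigma'$. So the points of $\pi(\Fix_n)$ are saddles with $p$ expanding multipliers.
There are $d^n-o(d^n)$ of them. By Lemma \ref{lem_count}, $f^n$ has only $o(d^n)$ other fixed
points. Therefore $d^{-n}\sum_{x\in Q_n}\delta_x$ converges to $\nu$. This holds for every
ergodic measure $\nu$ of entropy $\log d$, and in particular for $\mu$. So $\nu=\mu$. The
uniqueness among all invariant measures follows from the ergodic decomposition.
\end{proof}

\section{Examples and open problems}\label{s_ex}

Let $g=(g_1,g_2)$ be a H\'enon-like map of degree $d\geq2$ on a bidisc
$\Delta\times\Delta$. Consider, on $\Delta^2\times\Delta$, the map
$$f(z_1,z_2,w):=\big(g_1(z_1,w),\,2z_2,\,g_2(z_1,w)\big).$$
It is invertible and horizontal-like, with $p=2$ and main degree $d$. Let $S$ be the
horizontal Green current of $g$, regarded as a current of dimension $1$ in the hyperplane
$\{z_2=0\}$. Then $f_*S=dS$. So $d_1^+\geq d$ and (\ref{gap}) fails. The measure $\mu$ lives
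on this hyperplane and does not integrate $\log|z_2|$. In particular, the regularity
properties of $\mu$ proved in \cite{dns,bdr2} do not extend to all horizontal-like maps.

The same argument applies, on a slightly smaller domain, to every small perturbation of $f$
which preserves the hyperplane. This gives an infinite-dimensional family of maps which do
not satisfy (\ref{gap}). Taking products with the inverses of such maps, we obtain examples
with $d_{p-1}^+=d=d_{k-p-1}^-$.

The main remaining question is the following one.

\begin{question}\rm
Is the equilibrium measure of every invertible horizontal-like map exponentially mixing for
H\"older observables?
\end{question}

The proof of mixing in \cite{dns} uses test currents of the form $\varphi\,(T_+\otimes T_-)$.
These are not smooth, so Proposition \ref{prop_poly} does not apply to them, and it does not
give even a polynomial rate.

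\begin{question}\rm
Is the convergence in Theorem \ref{th_main} always exponentially fast? Under (\ref{gap}) and
for smooth $R$, this is \cite[Prop.~4.4]{dns}.
\end{question}

\begin{question}\rm
When (\ref{gap}) fails, is $\mu$ always supported on a proper analytic subset of $D$, as in
the above examples?
\end{question}

\small
\begin{thebibliography}{99}

\bibitem{atk}
G. Atkinson, Recurrence of co-cycles and random walks, {\it J. London Math. Soc. (2)},
{\bf 13} (1976), 486--488.

\bibitem{bls}
E. Bedford, M. Lyubich, J. Smillie, Polynomial diffeomorphisms of $\C^2$. IV: The measure of
maximal entropy and laminar currents, {\it Invent. Math.}, {\bf 112} (1993), 77--125.

\bibitem{bo}
S. Ben Ovadia, Symbolic dynamics for non-uniformly hyperbolic diffeomorphisms of compact
smooth manifolds, {\it J. Mod. Dyn.}, {\bf 13} (2018), 43--113.

\bibitem{bdr1}
F. Bianchi, T.-C. Dinh, K. Rakhimov, Monotonicity of dynamical degrees for H\'enon-like and
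polynomial-like maps, {\it Trans. Amer. Math. Soc.}, {\bf 377} (2024).
{\tt arXiv:2307.10665}

\bibitem{bdr2}
F. Bianchi, T.-C. Dinh, K. Rakhimov, H\"older continuity and laminarity of the Green currents
for H\'enon-like maps. {\tt arXiv:2407.01984}

\bibitem{buz}
J. Buzzi, The degree of Bowen factors and injective codings of diffeomorphisms,
{\it J. Mod. Dyn.}, {\bf 16} (2020), 1--36.

\bibitem{dem}
J.-P. Demailly, {\it Complex analytic and differential geometry}, online book.

\bibitem{dth}
H. de Th\'elin, Sur les exposants de Lyapounov des applications m\'eromorphes,
{\it Invent. Math.}, {\bf 172} (2008), 89--116.

\bibitem{dns}
T.-C. Dinh, V.-A. Nguy\^en, N. Sibony, Dynamics of horizontal-like maps in higher dimension,
{\it Adv. Math.}, {\bf 219} (2008), 1689--1721.

\bibitem{ds}
T.-C. Dinh, N. Sibony, Geometry of currents, intersection theory and dynamics of
horizontal-like maps, {\it Ann. Inst. Fourier}, {\bf 56} (2006), 423--457.

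\bibitem{duj}
R. Dujardin, H\'enon-like mappings in $\C^2$, {\it Amer. J. Math.}, {\bf 126} (2004), 439--472.

\bibitem{gur}
B.M. Gurevich, Topological entropy of a countable Markov chain, {\it Dokl. Akad. Nauk SSSR},
{\bf 187} (1969), 715--718; Shift entropy and Markov measures in the space of paths of a
countable graph, {\it ibid.}, {\bf 192} (1970), 963--965.

\bibitem{kh}
A. Katok, B. Hasselblatt, {\it Introduction to the modern theory of dynamical systems}, with a
supplement by A. Katok and L. Mendoza, Cambridge Univ. Press, 1995.

\bibitem{kit}
B. Kitchens, {\it Symbolic dynamics. One-sided, two-sided and countable state Markov shifts},
Springer, 1998.

\bibitem{ly}
F. Ledrappier, L.-S. Young, The metric entropy of diffeomorphisms. I. Characterization of
measures satisfying Pesin's entropy formula, {\it Ann. of Math. (2)}, {\bf 122} (1985),
509--539.

\bibitem{lz1}
M. Luo, Q. Zhou, Equidistribution of saddle periodic points for H\'enon-like maps.
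{\tt arXiv:2502.20103}

\bibitem{lz2}
M. Luo, Q. Zhou, Equidistribution of saddle periodic points for automorphisms on compact
K\"ahler manifolds. {\tt arXiv:2609.30204}

\bibitem{lz3}
M. Luo, Q. Zhou, Measures of maximal entropy for meromorphic maps on compact K\"ahler
manifolds. {\tt arXiv:2610.28617}

\bibitem{sar}
O. Sarig, Bernoulli equilibrium states for surface diffeomorphisms, {\it J. Mod. Dyn.},
{\bf 5} (2011), 593--608.

\end{thebibliography}
\end{document}
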